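\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bD}{\mathbf D}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}

\title{The particle content of non-relativistic Bose fields:\\
sharp thresholds for asymptotic completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The particle interpretation of a non-relativistic Bose field is analyzed for
smooth pair potentials decaying like $|x|^{-\mu}$. The theory is shown to be
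asymptotically complete, for every particle number, if
$\mu>(\sqrt{17}-3)/2$. For every smaller exponent a radial potential in three
dimensions is constructed for which completeness fails already for three
bosons. For distinguishable particles the same construction works for every
$\mu<\sqrt3-1$. So the exponent in the completeness theorems of Enss and
Derezi\'nski is optimal.
\end{abstract}

\section{Introduction}

This article is concerned with the particle interpretation of non-relativistic
Bose fields. Buchholz showed that a slight extension of the gauge invariant
resolvent algebra of such a field is stable under the dynamics for every
continuous pair potential vanishing at infinity \cite{Bu}. In that setting
particles have to be recovered from the observables at asymptotic times, by the
method of Araki and Haag \cite{ArHa}. For this step Buchholz relied on asymptotic
completeness for short range forces. He suggested that one might proceed
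directly, by excluding an analogue of singular continuous spectrum
\cite[Sec.~5.2]{Bu}. Behind this proposal lies the question for which forces the
field has a complete particle interpretation at all. We determine here the
critical rate of decay.

On the states with $n$ particles in $\RR^s$, the Hamiltonian is of the form
\begin{equation}\label{e1.1}
H=\sum_i P_i^2+\sum_{i<k}V_{ik}(Q_i-Q_k)\,,
\end{equation}
where all $V_{ik}$ coincide in case of the Bose field. We write $V\in\cS^\mu$ if
$V$ is real, even and smooth, and
$$
\|V\|_m\doteq\max_{|\alpha|\le m}\,\sup_x\,
(1+|x|)^{\mu+|\alpha|}\,|\partial^\alpha V(x)|<\infty\,,\qquad m=0,1,2,\dots
$$

Let us recall what is known. Completeness for $\mu>1$ is due to Sigal and Soffer
\cite{SiSo}, with later proofs by Graf \cite{Gr} and Yafaev \cite{Ya1}. It was
extended to $\mu>\sqrt3-1$ by Enss for three particles \cite{En} and by
Derezi\'nski for any number of particles \cite{De}. For $\mu<1/2$, Yafaev found
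three-body systems with additional scattering channels \cite{Ya2}. In the
interval $1/2<\mu\le\sqrt3-1$ completeness has been proved for three particles
under further hypotheses on the potentials, such as sign or virial conditions
\cite{Wa,Ge,Sk}. To our knowledge it has remained open since \cite{De} whether
the true threshold is $1/2$, $\sqrt3-1$, or a number in between.

We show that there are two thresholds,
$$
\mu_1\doteq\sqrt3-1=0.732\ldots\,,\qquad
\mu_2\doteq(\sqrt{17}-3)/2=0.561\ldots
$$
\begin{itemize}
\item[(i)] Identical particles with a potential in $\cS^\mu$, $\mu>\mu_2$, are
asymptotically complete for all $n$ and $s$ (Theorem~\ref{t3.4}).
\item[(ii)] For every $\mu<\mu_2$ there is a radial potential in $\cS^\mu$ for
which three bosons in $\RR^3$ are not asymptotically complete
(Theorem~\ref{t5.3}).
\item[(iii)] For every $\mu<\mu_1$ there are radial potentials in $\cS^\mu$ for
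which three distinguishable particles in $\RR^3$ are not asymptotically complete
(Theorem~\ref{t5.3}).
\end{itemize}
In (ii) and (iii) the failure does not depend on how the free dynamics is
modified.

The two numbers have a common origin. A cluster with vanishing internal velocity
can grow at most like $t^{2/(2+\mu)}$. The receding particles exert on it a tidal
potential of size $t^{-j-\mu}|x|^j$, where $j$ is the order of the first
non-vanishing multipole. This is integrable in time for $\mu>\mu_j$, the positive
root of $\mu^2+(j+1)\mu=2$. In general $j=1$. For identical particles the dipole
moment vanishes, so $j=2$. Statement (i) is obtained by combining this observation
with Derezi\'nski's convexity method, cf.\ \cite{De,DeGe,HuSi}.

The main point is that a non-integrable tidal potential can destroy completeness,
although it is far too weak to hold a pair together. It only has to move one
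energy level of the pair through another. We surround a bound state of zero energy
by a huge shallow well and let the tidal field of a third particle transfer it
into this well by an adiabatic passage. The new state has zero energy again, so
the step can be repeated indefinitely. The use of adiabatic motion for producing
extra channels is due to Yafaev \cite{Ya2}, cf.\ also \cite[Ch.~3]{DeGe}; there
the particle follows a moving minimum of the potential. Inductive constructions
of potentials on widely separated scales go back to Pearson \cite{Pe}.

In Sec.~2 we fix the notion of completeness and state the known results which we
use. Section~3 contains the proof of (i). The spectrum of a pair in the
surrounding well is analyzed in Sec.~4, one estimate being deferred to an
appendix. Statements (ii) and (iii) are proved in Sec.~5. We conclude with a
summary and outlook.

\section{Framework}

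We remove the center of mass and consider $H$ on $L^2(X)$, where
$X=\{\bx\in\RR^{ns}:\sum_i x_i=0\}$. A partition $a$ of the particles into
clusters determines an orthogonal splitting $X=X_a\oplus X^a$, $\bx=(y,x)$. Here
$y$ describes the centers of the clusters and $x$ the internal coordinates. One
has
$$
H=-\Delta_y+H^a+I_a(y,x)\,,
$$
where $H^a$ acts on $L^2(X^a)$ and $I_a$ is the sum of the potentials between
different clusters. Let $Z_a\subset X_a$ be the set where all centers are
distinct. These sets form a partition of $X$. We denote by $\cH_{pp}(H^a)$ the
closed span of the eigenvectors of $H^a$.

\medskip\noindent\textit{Channels:} \
Let $1/2<\mu<1$. With $v$ standing for $y/t$, define the unitaries
$$
(L_tF)(y,x)\doteq t^{-\dim X_a/2}\,e^{iy^2/4t}\,F(y/t,x)\,,\qquad
D_a(t)\doteq L_t\,e^{-i\Theta_a(t,v)}\,,
$$
where $\Theta_a(t,v)\doteq\int_1^t dt'\,I_a(t'v,0)$. The operators $D_a(t)$ are
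the configuration space version of Dollard's modified free dynamics. A direct
computation gives
\begin{equation}\label{e2.1}
(i\partial_t+\Delta_y)\,L_t=L_t\,(i\partial_t+t^{-2}\Delta_v)\,.
\end{equation}

\medskip\noindent\textbf{Definition:} \ A vector $\Psi$ is a \emph{scattering
state} in the channel $a$ if there is some $F\in L^2(X_a)\otimes\cH_{pp}(H^a)$
such that
$$
\lim_{t\to\infty}\|e^{-itH}\Psi-D_a(t)\,e^{-itH^a}F\|=0\,.
$$
For the partition with a single cluster these are the bound states. The system is
\emph{asymptotically complete} if the scattering states span $L^2(X)$.

\medskip
In a scattering state, two particles of the same cluster keep a bounded distance
in probability, and two particles of different clusters separate linearly in time.
So, for any $t_k\to\infty$,
\begin{equation}\label{e2.2}
\lim_{k\to\infty}\big\|\one\big(k\le|x_1-x_2|\le 2t_k/k\big)\,e^{-it_kH}\Psi\big\|=0\,.
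\end{equation}
This property is shared by all customary modifications of the free dynamics.

\medskip\noindent\textit{Known results:} \
We use three facts. The first two hold for all potentials in $\cS^\mu$, $\mu>0$,
and are due to Derezi\'nski \cite{De}, cf.\ \cite[Ch.~6]{DeGe}. The third one is
due to Yafaev \cite{Ya1}, cf.\ \cite{HuSi}.

\smallskip\noindent
(A) \emph{Asymptotic velocity.} There is a normalized spectral measure $E^+$ on
$X$, commuting with $H$, such that $e^{itH}f(\bx/t)e^{-itH}\to\int f\,dE^+$
strongly for $f\in C_0(X)$. The range of $E^+(\{0\})$ is $\cH_{pp}(H)$.

\smallskip\noindent
(B) \emph{Separation of clusters.} Let $K\subset Z_a$ be compact. Let
$J\in C_c^\infty(X)$ be equal to $1$ near $K$ and vanish near all points where two
particles of different clusters coincide. Let $U(t)$ be the propagator, starting
at time $1$, of
\begin{equation}\label{e2.3}
-\Delta_y+H^a+W(t)\,,\qquad W(t,\bx)\doteq J(\bx/t)\,I_a(\bx)\,.
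\end{equation}
Then $U(t)^*e^{-itH}E^+(K)$ converges strongly for $t\to\infty$.

\smallskip\noindent
(C) \emph{Convex functions.} There are a smooth convex function $g>0$ on $X^a$,
homogeneous of degree one outside a compact set, and a constant $c>0$ with the
following property. If $i,k$ belong to the same cluster and $|q_i-q_k|<c$, then
$\nabla g(q)$ is orthogonal to the gradient of every function of $q_i-q_k$.

\section{Completeness above the threshold}

In this section all $V_{ik}$ are equal to some $V\in\cS^\mu$, $\mu>\mu_2$. We may
assume $\mu<2/3$. Then we can fix $\delta,\epsilon>0$ with
\begin{equation}\label{e3.1}
3/4<2/(2+\mu)<\delta<\delta+\epsilon<(1+\mu)/2\,.
\end{equation}
Fix $a$, $K$ and $J$ as in (B), where $J$ does not depend on $x$ near $x=0$ and
$X^a\neq\{0\}$. One has $|\partial^\alpha W(t)|\le C_\alpha t^{-\mu-|\alpha|}$.
The positions of the members of a cluster relative to its center add up to $0$,
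and all pair potentials are the same. Hence $\nabla_xI_a(y,0)=0$, and
\begin{equation}\label{e3.2}
|W-W_0|\le C\,t^{-2-\mu}|x|^2\,,\qquad W_0(t,y)\doteq W(t,y,0)\,.
\end{equation}
Let $U_0(t)$ be the propagator obtained by replacing $W$ by $W_0$. We write $\bD$
for the Heisenberg derivative with regard to either dynamics.

Put $p=-i\nabla_x$ and $\|\psi\|_\pm\doteq\|(1+p^2)^{\pm1/2}\psi\|$. Since
$|\nabla_xW|\le Ct^{-1-\mu}$, the expectation values of $H^a$ stay bounded. So
$U(t)$, $U_0(t)$ and their inverses are uniformly bounded in both norms. We call a
family of forms \emph{negligible} if it is bounded by
$Ct^{-\epsilon'}\|\varphi\|_+\|\psi\|_+$ for some $\epsilon'>0$, and we write
$\equiv$ for equality up to such forms. All computations are performed on Schwartz
functions and extended by continuity.

We introduce $q\doteq t^{-\delta}x$, $\pi\doteq2t^{1-\delta}p$, and the operators
$$
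\gamma\doteq g(q)\,,\qquad
\beta\doteq\tfrac12(\nabla g(q)\,\pi+\pi\,\nabla g(q))+\delta g_0(q)\,,\qquad
\Pi\doteq(\pi-\delta q)\,g''(q)\,(\pi-\delta q)\ge0\,,
$$
where $g_0\doteq g-q\nabla g$ has compact support. They satisfy
\begin{equation}\label{e3.3}
t\bD\gamma=\beta-\delta\gamma\,,\qquad
t\bD\beta=(1-\delta)\beta+\Pi-\delta(1-\delta)g_0(q)+O(t^{-\epsilon'})\,.
\end{equation}
The remainder is $-t^{2-4\delta}\Delta^2g-2t^{2-\delta}\nabla g\cdot\nabla_x\mathcal V$,
where $\mathcal V$ is the total potential in \eqref{e2.3}, or its counterpart with
$W_0$. By (C) its norm is
$O(t^{2-4\delta}+t^{2-\delta(2+\mu)}+t^{1-\delta-\mu})$.

Pick a real Schwartz function $u$ with $\int u^2=1$ whose Fourier transform has
support in $[-1,1]$, and put $f(\lambda)\doteq\int_\lambda^\infty u^2$. Pick a
function $G$ which vanishes below $4$, equals $1$ above $5$, and satisfies
$G=G_1^2$, $G'=G_2^2$ with smooth $G_1,G_2$. For $\theta\ge0$ put
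$$
A_\theta\doteq\beta-t^\epsilon-\theta t^{1-\delta}\,,\qquad
B_\theta\doteq t^{-\epsilon}(\gamma-\theta t^{-\delta})\,.
$$

\begin{lemma}\label{l3.1}
Let $\Phi=f(A_\theta)$ or $\Phi=G(B_\theta)f(A_0)$. For large $t$ there is a
non-negative form $Q(t)$, the same for both dynamics, such that
$t\bD\Phi\equiv-Q(t)$. The bounds on the negligible forms are uniform in $\theta$.
\end{lemma}

\begin{proof}
Let $A=A_\theta$. The commutator of $A$ with a function of $q$ having bounded
derivatives is $O(t^{1-2\delta})$, in the operator norms belonging to $\|\cdot\|$
and $\|\cdot\|_+$. Also $\|[A,p]\psi\|\le Ct^{1-2\delta}\|\psi\|_+$. So the
operators $e^{i\sigma A}$, $|\sigma|\le2$, are uniformly bounded in $\|\cdot\|_+$.
By Fourier transformation the same holds for $u(A)$ and $f(A)$, and their
commutators with such functions of $q$ are $O(t^{1-2\delta})$. The form $\Pi$ is of
order $t^{2-2\delta}$, and $[A,\Pi]$ is of order $t^{3-4\delta}$. The latter is
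negligible by \eqref{e3.1}.

According to \eqref{e3.3}, with $2c\doteq1-\delta-\epsilon>0$,
$$
t\bD A\equiv(1-\delta)A+2ct^\epsilon-\delta(1-\delta)g_0(q)+\Pi\,.
$$
This commutes with $e^{i\sigma A}$ up to negligible forms. Writing
$u(\lambda)^2=\int d\sigma\,k(\sigma)e^{i\sigma\lambda}$, we get
$$
t\bD f(A)=-\int\!d\sigma\,k(\sigma)\!\int_0^1\!d\sigma'\,
e^{i\sigma\sigma'A}\,(t\bD A)\,e^{i\sigma(1-\sigma')A}
\equiv-u(A)\,(t\bD A)\,u(A)\,.
$$
Since $u$ decreases rapidly, we may replace $(1-\delta)A+ct^\epsilon$ by its
positive part. The remaining terms $ct^\epsilon-\delta(1-\delta)g_0+\Pi$ are
non-negative for large $t$. This proves the first case; call the resulting form
$Q_1$.

Now let $A=A_0$ and $B=B_\theta$. Then
$t\bD B=t^{-\epsilon}A+1-(\delta+\epsilon)B$, and $t\bD G(B)=G_2(B)(t\bD B)G_2(B)$
because $A$ is of first order. On the support of $G_2$ one has
$(\delta+\epsilon)B>2$. Put $G_3(B)\doteq G_2(B)((\delta+\epsilon)B-2)^{1/2}$. The
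preceding commutator bounds give
$$
t\bD\big(G(B)f(A)\big)\equiv-G_2\,(1-t^{-\epsilon}A)f(A)\,G_2-G_3\,f(A)\,G_3-G_1Q_1G_1\,.
$$
As $f$ decreases rapidly at $+\infty$, we may replace $1-t^{-\epsilon}A$ by its
positive part.
\end{proof}

Let $\psi(t)$ be a solution for either dynamics and $\psi=\psi(1)$. The operators
$\Phi$ are bounded by $1$. So the lemma implies, for large $t'\le t$,
\begin{equation}\label{e3.4}
\mathrm{Re}\,\langle\Phi\rangle_{\psi(t)}\le
\mathrm{Re}\,\langle\Phi\rangle_{\psi(t')}+Ct'^{-\epsilon'}\|\psi\|_+^2\,,
\qquad
\int_{t'}^\infty\frac{dt}t\,Q(t)[\psi(t)]\le C\|\psi\|_+^2\,.
\end{equation}

\begin{lemma}\label{l3.2}
Let $\|\psi\|_+<\infty$ and let $x/t$ tend to $0$ in probability in the states
$\psi(t)=U(t)\psi$. Then $\|(1-G(B_0))f(A_0)\psi(t)-\psi(t)\|\to0$.
\end{lemma}

\begin{proof}
Put $b_t\doteq t^{\delta-1}\beta=\bD(t^\delta\gamma)$. One has
$\|b_t\varphi\|\le C\|\varphi\|_+$, and $\bD b_t\ge-Ct^{\delta-2}$ by \eqref{e3.3}.
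So, for suitable $C'$, the forms $U^*b_tU-C't^{\delta-1}$ are increasing and
uniformly bounded with regard to $\|\cdot\|_+$. Hence $U^*b_tU\psi$ converges in
$\|\cdot\|_-$. Its scalar product with a Schwartz function $\varphi$ has the same
limit as $\langle t^{\delta-1}\gamma\,U\varphi,\psi(t)\rangle$. This limit is $0$,
because $\|t^{\delta-1}\gamma\,U\varphi\|$ is bounded and $t^{\delta-1}\gamma$
tends to $0$ in probability in $\psi(t)$. Thus $\|b_t\psi(t)\|_-\to0$.

Let $\theta>0$. Since $b_t-\theta=t^{\delta-1}(A_\theta+t^\epsilon)$ and $1-f$
decreases rapidly at $-\infty$,
$$
\theta\,\langle1-f(A_\theta)\rangle_{\psi(t)}\le
\|(1-f(A_\theta))\psi(t)\|_+\,\|b_t\psi(t)\|_-+o(1)\to0\,.
$$
By \eqref{e3.4} we conclude that
$\langle1-f(A_\theta)\rangle_{\psi(t')}\le Ct'^{-\epsilon'}\|\psi\|_+^2$, uniformly
in $\theta$. Letting $\theta\to0$ at fixed $t'$, we find
$(1-f(A_0))\psi(t')\to0$.

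Next, $\|G(B_\theta)-G(B_0)\|\to0$ for fixed $\theta$ and $t\to\infty$. So
\eqref{e3.4} and the preceding step give
$$
\limsup_{t\to\infty}\,\langle G(B_0)\rangle_{\psi(t)}\le
\|G(B_\theta)\psi(t')\|\,\|\psi\|+Ct'^{-\epsilon'}\|\psi\|_+^2\,.
$$
The right hand side vanishes if first $\theta$ and then $t'$ tend to infinity.
\end{proof}

\begin{proposition}\label{p3.3}
For $\psi$ as in Lemma~\ref{l3.2}, the limit
$\psi_0=\lim_{t\to\infty}U_0(t)^*U(t)\psi$ exists and belongs to
$L^2(X_a)\otimes\cH_{pp}(H^a)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l3.2} we may insert $\Phi=(1-G(B_0))f(A_0)$ between the propagators.
One has
$$
\tfrac d{dt}\langle U_0\varphi,\Phi\,U\psi\rangle=
\langle U_0\varphi,(\bD\Phi+i(W_0-W)\Phi)\,U\psi\rangle\,.
$$
On the support of $1-G(B_0)$ we have $|x|\le Ct^{\delta+\epsilon}$. So
$\|(W_0-W)\Phi\|\le Ct^{-2-\mu+2(\delta+\epsilon)}$ by \eqref{e3.2}, which is
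integrable by \eqref{e3.1}. Up to a negligible form, $t\bD\Phi$ is the difference
of the two non-negative forms in Lemma~\ref{l3.1}. We apply to each of them the
Cauchy--Schwarz inequality and \eqref{e3.4}, for both dynamics. It follows that
$U_0^*\Phi\,U\psi$ is a Cauchy family in $\|\cdot\|_-$. It is bounded in
$\|\cdot\|_+$, so it converges in norm.

The operator $U_0(t)$ is the tensor product of a propagator $U_a(t)$ on $L^2(X_a)$
and $e^{-i(t-1)H^a}$. Hence $x/t$ tends to $0$ in probability in
$e^{-itH^a}\psi_0$. The last assertion follows from (A), applied to $H^a$.
\end{proof}

\begin{theorem}\label{t3.4}
Let $V\in\cS^\mu$ with $\mu>(\sqrt{17}-3)/2$. Then the system of $n$ identical
particles in $\RR^s$ with pair potential $V$ is asymptotically complete for all
$n$ and $s$. In particular, this holds for the Bose field.
\end{theorem}

\begin{proof}
Let $K\subset Z_a$ be compact and let $\Psi=E^+(K)\Psi$ lie in the domain of $H$.
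By (A) such vectors span a dense subspace. The scattering states in each channel
form a closed subspace. So it suffices to show that $\Psi$ is a scattering state.

By (B), $\psi=\lim U(t)^*e^{-itH}\Psi$ exists. It satisfies the assumptions of
Lemma~\ref{l3.2}, so $e^{-itH}\Psi-U_0(t)\psi_0\to0$ with $\psi_0$ as in
Proposition~\ref{p3.3}. If $X^a=\{0\}$, this holds with $\psi_0=\psi$.

It remains to compare $U_a(t)$ with $D_a(t)$. By \eqref{e2.1},
$F(t)=L_t^{-1}U_a(t)\varphi$ solves
$$
i\partial_tF=\big(-t^{-2}\Delta_v+J(v,0)\,I_a(tv,0)\big)F\,.
$$
The $v$-derivatives of this potential are $O(t^{-\mu})$. For Schwartz functions
$\varphi$, Duhamel's formula therefore yields $\|\nabla_vF\|\le Ct^{1-\mu}$ and
$\|\Delta_vF\|\le Ct^{2-2\mu}$. Since $t^{-2\mu}$ is integrable,
$e^{iJ\Theta_a}F(t)$ converges, and by unitarity this extends to all $\varphi$.
For the vector at hand the limit is supported in $v\in K$, where $J=1$.
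\end{proof}

\section{Spectrum of the pair}

We turn to the counterexamples and put $s=3$. Fix $j\in\{1,2\}$ and
$1/2<\mu<\mu_j$. The latter inequality says precisely that there is some $\nu$
with
\begin{equation}\label{e4.1}
j/(1-\mu)<2\nu<1+2/\mu\,.
\end{equation}
Note that $1<\nu<5/2$. We put $\nu_\ell\doteq(\nu^2+\ell(\ell+1))^{1/2}$ and
$r=|x|$. Functions of angular momentum $\ell$ are represented by their reduced
radial functions in $L^2(\RR_+)$.

\medskip\noindent\textbf{Definition:} \ A smooth radial potential $V$ is
\emph{admissible} if $V=(\nu^2-1/4)\,r^{-2}$ for large $r$, say $r\ge r_0$, and if
$h=-\Delta+V$ has an eigenfunction of zero energy for $\ell=0$, but none for
$\ell=1,2$. The normalized eigenfunction is denoted by $\phi$, with
$\phi(r)=c\,r^{1/2-\nu}$, $c>0$, for $r\ge r_0$.

\medskip
An example is $V=\Delta\psi/\psi$, where $\psi$ is a smooth positive radial
function on $\RR^3$ which equals $|x|^{-1/2-\nu}$ for large $|x|$.

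Given an admissible $V$, we construct a new admissible potential. Let
$0\le\chi\le1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
For $\xi_0>0$ consider
\begin{equation}\label{e4.2}
-g''+\big((\nu_\ell^2-1/4)\,\xi^{-2}+\chi(\xi/\xi_0)-1\big)\,g=0\,,\qquad\xi>0\,.
\end{equation}
Let $g_\ell$ be the solution which equals $\xi^{1/2+\nu_\ell}$ for $\xi\le\xi_0$.
For large $\xi$ it behaves like $N_\ell\sin(\xi+\vartheta_\ell)$, $N_\ell>0$. For
$\xi_0\to0$ it tends to a multiple of $\xi^{1/2}J_{\nu_\ell}(\xi)$, so
$\vartheta_\ell\to\pi/4-\pi\nu_\ell/2$. Since $0<\nu_1-\nu<1$ and $0<\nu_2-\nu<2$,
we can fix $\xi_0$ such that
\begin{equation}\label{e4.3}
0<\vartheta_0-\vartheta_1<\pi/2\,,\qquad0<\vartheta_0-\vartheta_2<\pi\,.
\end{equation}
For $\ell=0$ let $g_-$ be the solution which equals $\xi^{1/2-\nu}$ for
$\xi\le\xi_0$. As the Wronskian is constant, it behaves like
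$(2\nu/N_0)\cos(\xi+\vartheta_0)+N_-\sin(\xi+\vartheta_0)$ for some real $N_-$.

The new potential depends on parameters $\eta,\lambda\in(0,1)$ and
$\tau,\rho\ge1$. We put
\begin{gather*}
d\doteq(-1)^j\lambda^2\,,\qquad\Gamma\doteq\eta^2\lambda^4\,,\qquad
T\doteq\Gamma\,(N_0/2\nu c)^2\rho^{2\nu}\,,\qquad
D\doteq(d-\Gamma N_-N_0/2\nu)/T\,,\\
R_0\doteq2T/\rho\,,\qquad b\doteq R_0/\log\rho\,,\qquad Z\doteq\tau T/\lambda^2\,.
\end{gather*}
The radius $R$ of the well will be chosen with $|R-R_0|\le2\pi\rho$. The symbols
$o(1)$ and $O(\cdot)$ refer to $\rho\to\infty$, the other parameters being fixed,
unless stated otherwise. Thus $\rho\ll R\ll T$, and $R$ is of order
$\rho^{2\nu-1}$.

Let $w$ be a smooth function with $w=-1$ on $(-\infty,0]$, $w'>0$ on $(0,1)$,
$w=1$ on $[1,2]$, $w\ge0$ on $[2,3]$ and $w=0$ on $[3,\infty)$. We define
\begin{align}
\wt V(r)&\doteq V(r)+(D+\rho^{-2})\,\chi(r/\xi_0\rho)
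+\rho^{-2}\,w((r-R)/b)+V_{\rm t}(r)\,,\label{e4.4}\\
V_{\rm t}(r)&\doteq\kappa\,T^{-1}(\lambda Z/R)^j\,k(r/Z)\,(1-\chi(r/2R))\,,
\qquad k(r)\doteq r^j\chi(r)\,.\notag
\end{align}
Here $\kappa\doteq(24\tan(\vartheta_0-\vartheta_1))^{1/2}$ for $j=1$ and
$\kappa\doteq12$ for $j=2$. The second and third term in \eqref{e4.4} describe a
well of depth $\rho^{-2}$, closed at $r=R$ by a wall. The term $V_{\rm t}\ge0$
lies outside the wall and will generate the tidal field. For every $m$,
\begin{equation}\label{e4.5}
\|\wt V-V\|_m=O\big(\rho^{-2}R^\mu(\log\rho)^m+T^{j-1+\mu}R^{-j}\big)=o(1)\,.
\end{equation}
The two inequalities in \eqref{e4.1} are exactly what is needed here.

We study the solutions of $\wt h u=(e/T)u$, where $\wt h=-\Delta+\wt V$ and
$|e|\le1$. Put $\rho_1\doteq(\rho R)^{1/2}$ and
$$
\varphi(e)\doteq\operatorname{arccot}((d-e)/\Gamma)\in(0,\pi)\,,\qquad
n(e)\doteq(\Gamma^2+(e-d)^2)/\Gamma\,.
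$$

\begin{lemma}\label{l4.1}
For $\ell=0$ the regular solution $u_e$ can be normalized such that
$\|u_e-\phi\|_{L^2(0,\rho_1)}=o(1)$ and
\begin{equation}\label{e4.6}
u_e(r)=(2n(e)/R)^{1/2}\,\big[\sin\big(r/\rho+er/R+\vartheta_0+\varphi(e)\big)+o(1)\big]\,,
\qquad\rho_1\le r\le R\,.
\end{equation}
Moreover, with $C_0$ depending only on $V$,
\begin{equation}\label{e4.7}
|u_e(r)|+\min(r,\rho)\,|u_e'(r)|\le C_0\,r^{1/2-\nu}+O(R^{-1/2})\,,\qquad r_0\le r\le R\,.
\end{equation}
For $\ell=1,2$ the regular solution is, on $[\rho_1,R]$, a multiple of
$\sin(r/\rho+er/R+\vartheta_\ell)+o(1)$. These relations are uniform in $e,r,R$,
and they hold for $\rho u'$ with the sine replaced by the cosine.
\end{lemma}

\begin{proof}
For $r\le\xi_0\rho$ we are dealing with the potential $V$ at the energy
$E\doteq e/T-D=O(\rho^{-2\nu})$. Let $\ell=0$, and let $\zeta$ be the zero energy
solution which equals $r^{1/2+\nu}/2\nu c$ for $r\ge r_0$. Then
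$\phi\zeta'-\phi'\zeta=1$. Variation of constants gives $u_e=\alpha\phi+\beta\zeta$
and $u_e'=\alpha\phi'+\beta\zeta'$, where
$$
\alpha(r)=1+E\int_0^r\zeta u_e\,,\qquad\beta(r)=-E\int_0^r\phi\,u_e\,.
$$
On $[0,\xi_0\rho]$ one has $|E|\int|\phi\zeta|=O(\rho^{2-2\nu})$ and
$E^2\int\zeta^2=O(\rho^{2-2\nu})$. Hence $\sup|\beta|\le2|E|\sup|\alpha|$, and
therefore $\alpha=1+o(1)$ and $\beta=-E(\int_0^r\phi^2+o(1))$. This proves the
assertions in this region.

For $\xi_0\rho\le r\le R$ the equation in the variable $\xi=r/\rho$ is
\eqref{e4.2}, with a perturbation of size $O(\rho^{2-2\nu})$. So on compact sets of
$\xi$
$$
\rho^{\nu-1/2}\,u_e=c\,g_-(\xi)-(E\rho^{2\nu}/2\nu c)\,g_0(\xi)+o(1)\,,
$$
and likewise for the derivative. By the definition of $T$ and $D$, the right hand
side behaves for large $\xi$ like
$$
(2\nu c/N_0)\,\big[\cos(\xi+\vartheta_0)+\Gamma^{-1}(d-e)\sin(\xi+\vartheta_0)\big]\,.
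$$
For $\xi\ge2\xi_0$ the equation is the free one with wave number
$(1+e\rho^2/T)^{1/2}$, perturbed by the integrable term $(\nu^2-1/4)\xi^{-2}$. The
wave number times $\xi$ equals $r/\rho+er/R+o(1)$. Since
$(2\nu c/N_0)^2\rho^{1-2\nu}=2\Gamma/R_0$, we obtain \eqref{e4.6} and
\eqref{e4.7}. The interval $[\xi_0\rho,\rho_1]$ contributes $o(1)$ to the norm.

For $\ell=1,2$ the regular zero energy solution for $V$ grows like
$r^{1/2+\nu_\ell}$, because $V$ is admissible. We pair it with the solution
decaying like $r^{1/2-\nu_\ell}$. Variation of constants now produces only a
relative error $O(|E|\int_0^{\xi_0\rho}r\,dr)=o(1)$. So the regular solution is
asymptotically proportional to $g_\ell$, and we conclude as before.
\end{proof}

We define the \emph{phase} of a real solution at $r$ as
$\operatorname{arccot}(\rho u'(r)/u(r))$ modulo $\pi$, and we put
$R_+\doteq R+2b$. The following lemma is proved in the appendix.

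\begin{lemma}\label{l4.2}
Let $u$ be a real solution of $-u''+\rho^{-2}w((r-R)/b)\,u=p(r)\,u$ on $[R,R_+]$,
where $\sup|p|=O(1/T)$, $uu'\le0$ at $R_+$, and $u(R)^2+\rho^2u'(R)^2=1$. Then
$\int u^2=O(b)$. The phase of $u$ at $R$ is $\vartheta_*(\rho)+o(1)$, where
$\vartheta_*$ does not depend on $u$, $p$ and $R$.
\end{lemma}

For $r\ge R_+$ one has $\wt V\ge(\nu^2-1/4)r^{-2}$. So for each $\ell$ the decaying
zero energy solution can be taken positive, decreasing and convex there, and it is
bounded by $(r/R_+)^{1/2-\nu}$ times its value at $R_+$. Let $\fh$ be the operator
$T\wt h$ on the ball $r\le R_+$, restricted to $\ell\le2$. We impose at $R_+$ the
Robin conditions satisfied by these solutions. Thus $0$ is an eigenvalue of $\fh$
in some sector if and only if it is an eigenvalue of $\wt h$ in that sector.

Fix $0<e_0<1$ such that the two differences in \eqref{e4.3} have a distance larger
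than $2e_0$ from $\pi\ZZ$. Let $P$ be the spectral projection of $\fh$ for
$[-e_0,e_0]$, and let $\omega$ be the function which equals
$(2/R)^{1/2}\sin(r/\rho+\vartheta_0+\varphi(0))$ on $[\rho_1,R]$ and vanishes
elsewhere.

\begin{proposition}\label{p4.3}
Let $\eta,\tau$ be given, let $\lambda$ be sufficiently small and then $\rho$
sufficiently large. One can choose $R$ such that $\wt V$ is admissible, with
eigenfunction $\wt\phi$. The range of $P$ is two-dimensional and lies in the sector
$\ell=0$. It has an orthonormal basis $\psi_{\rm in},\psi_{\rm out}$ such that
$\wt\phi$ is proportional to $\eta\psi_{\rm in}+\psi_{\rm out}$ on the ball. If
first $\rho\to\infty$ and then $\lambda\to0$, one has
$$
\|\psi_{\rm in}-\phi\|\to0\,,\qquad\|\psi_{\rm out}-\omega\|\to0\,,\qquad
d^{-1}\fh P\to\begin{pmatrix}1&-\eta\\-\eta&\eta^2\end{pmatrix},
$$
and, with $\fh_1$ denoting the restriction of $\fh$ to $\ell=1$,
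\begin{equation}\label{e4.8}
\langle(r/R)\,\omega,\,\fh_1^{-1}\,(r/R)\,\omega\rangle\to\tfrac14\cot(\vartheta_0-\vartheta_1)\,.
\end{equation}
\end{proposition}

\begin{proof}
A number $e$ is an eigenvalue if and only if the regular solution and the solution
obeying the boundary condition have the same phase at $R$. For $e=0$, $\ell=0$ the
difference of these phases is continuous in $R$. By the two lemmas it equals
$R/\rho+\vartheta_0+\varphi(0)-\vartheta_*+o(1)$. So it vanishes for some $R$ in
the allowed range, which we fix. Then the difference of the phases at $e$ is
$$
e+\varphi(e)-\varphi(0)+o(1)\quad(\ell=0)\,,\qquad
e+\vartheta_\ell-\vartheta_0-\varphi(0)+o(1)\quad(\ell=1,2)\,.
$$
For $\lambda\to0$ one has $\varphi(0)\to0$ modulo $\pi$. Hence there are no
eigenvalues in $[-e_0,e_0]$ for $\ell=1,2$, and $\wt V$ is admissible.

For $\ell=0$ the exact difference of the phases is strictly increasing in $e$, by
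Sturm's theorem. For small $\lambda$ it runs from about $-e_0$ to about $e_0+\pi$,
up to a common multiple of $\pi$. So there are exactly two eigenvalues, $0$ and
$e_1$. For fixed $t\ne1$ and $\lambda\to0$,
$$
td+\varphi(td)-\varphi(0)=d\,t\,(1+\eta^2-t)/(1-t)+O(d^3)\quad\text{modulo }\pi\,.
$$
Thus $e_1/d\to1+\eta^2$. It follows that $n(0)\to\eta^{-2}$ and $n(e_1)\to\eta^2$.

By the two lemmas, $\|u_e\|^2=1+n(e)+o(1)$ for both eigenfunctions. Let
$\psi_0,\psi_1$ be the normalized ones, belonging to $0$ and $e_1$, and let
$N\doteq(1+\eta^2)^{-1/2}$. Then
$$
\|\psi_0-N(\eta\phi+\omega)\|\to0\,,\qquad\langle\phi,\psi_1\rangle\to N\,.
$$
Put $\psi_{\rm in}\doteq N(\psi_1+\eta\psi_0)$ and
$\psi_{\rm out}\doteq N(\psi_0-\eta\psi_1)$. Then
$\langle\phi,\psi_{\rm in}\rangle\to1$, which gives the first limit. The second
one follows from $\psi_0=N(\eta\psi_{\rm in}+\psi_{\rm out})$, and the third one
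from $\fh P=e_1|\psi_1\rangle\langle\psi_1|$.

Finally, put $\vartheta\doteq\vartheta_0+\varphi(0)-\vartheta_1$. For $\ell=1$,
$e=0$ the solution obeying the boundary condition has at $R$ the phase of $\psi_0$,
up to $o(1)$. So the kernel of $\fh_1^{-1}$ is, for $\rho_1\le r\le r'\le R$,
$$
\frac{\rho}{T\sin\vartheta}\,
\big[\sin(r/\rho+\vartheta_1)\sin(r'/\rho+\vartheta_1+\vartheta)+o(1)\big]\,.
$$
Averaging over the oscillations, we find for the left hand side of \eqref{e4.8}
the value
$$
\frac{\rho\cot\vartheta}{TR}\iint_{r<r'<R}\!dr\,dr'\,\frac{rr'}{R^2}+o(1)
=\tfrac14\cot\vartheta+o(1)\,.\qedhere
$$
\end{proof}

\section{Dynamics of three particles}

We consider three particles with $V_{12}=V_{23}=V(\,\cdot/\sqrt2)$ and
$V_{13}=(-1)^jV(\,\cdot/\sqrt2)$. For $j=2$ they are identical. In the coordinates
$x=(x_1-x_2)/\sqrt2$ and $z=(x_3-(x_1+x_2)/2)/\sqrt2$ one has
$$
H=-\tfrac34\Delta_z+h+I(z,x)\,,\qquad I(z,x)=V(z+x/2)+(-1)^jV(z-x/2)\,.
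$$
Let $D(t)$ be the operator $D_a(t)$ for the partition $\{12\}\{3\}$. We now write
$v$ for $z/t$, a constant multiple of the variable used in Sec.~2. Put
$K\doteq\{1\le|v|\le2\}$ and $\cJ(t)\doteq I(tv,x)-I(tv,0)$. By Taylor's formula,
\begin{equation}\label{e5.1}
|\cJ(t)|\le C\,\|V\|_2\,t^{-j-\mu}|x|^j\,,\qquad v\in K\,,\ |x|\le t\,.
\end{equation}

\begin{lemma}\label{l5.1}
Let $F(t,v,x)$ be smooth and have compact support in $(v,x)$, with $v\in K$. Then
$$
\Big\|\frac d{dt}\,e^{itH}D(t)F(t)\Big\|\le\|(i\partial_t-h-\cJ(t))F(t)\|
+C\,t^{-2\mu}\sum_{|\alpha|\le2}\|\partial_v^\alpha F(t)\|\,,
$$
where $C$ depends only on a bound on $\|V\|_2$. If $V$ is admissible and
$f\in C_c^\infty(K)$, the following limit exists,
$$
\Psi(V,f)\doteq\lim_{t\to\infty}e^{itH}D(t)(f\otimes\phi)\,.
$$
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{e2.1}, since the first and second
$v$-derivatives of $\Theta_a$ are bounded by $Ct^{1-\mu}$ on $K$. For the second
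one take $F=f(v)\chi(r/\sqrt t)\phi(r)$. Then
$\|(i\partial_t-h)F\|\le Ct^{-(1+\nu)/2}$ and $\|\cJ F\|\le Ct^{-\mu-j/2}$ for
large $t$. All terms are integrable because $\nu>1$ and $\mu>1/2$.
\end{proof}

The next proposition contains the transfer into the well. It says that one and the
same initial state ends up in the old bound state for the old potential, and in
the new bound state for the new potential.

\begin{proposition}\label{p5.2}
Let $V$ be admissible, $f\in C_c^\infty(K)$, $\varepsilon>0$ and $m\ge2$. There
are an admissible potential $\wt V$ and $\wt f\in C_c^\infty(K)$ such that
$$
\|\wt V-V\|_m<\varepsilon\,,\qquad
\|\Psi(\wt V,\wt f)-\Psi(V,f)\|<\varepsilon\,,\qquad
\|\one(r\le m)\,\wt\phi\|<\varepsilon\,.
$$
\end{proposition}

\begin{proof}
We take $\wt V$ from Proposition~\ref{p4.3}. The parameters, including an initial
time $t_0$, are chosen in the order $t_0,\eta,\tau,\lambda,\rho$. The first
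inequality follows from \eqref{e4.5}. The third one holds for small $\eta$, since
$\omega$ vanishes on $[0,\rho_1]$. For the second one we apply Lemma~\ref{l5.1},
with the potential $\wt V$, on three time intervals. Constants $C_0$ depend only
on $V$ and $f$.

\smallskip\noindent
\emph{Step 1: $t_0\le t\le5R$.} \ Put $F=f(v)\chi(r/\sqrt t)\,u_0(r)$, where $u_0$
is the zero energy solution in Lemma~\ref{l4.1}. By \eqref{e4.7},
$$
\|(i\partial_t-\wt h)F\|\le C_0t^{-(1+\nu)/2}+O(R^{-1/2})\,(t^{-3/4}+\rho^{-1}t^{-1/4})\,.
$$
The integral of the last term is $O(R^{-1/4}+R^{1/4}/\rho)$. This is $o(1)$
because $\nu<5/2$. The remaining terms in Lemma~\ref{l5.1} are bounded by
$C_0(t^{-\mu-j/2}+t^{-2\mu})$. So the total error on this interval is at most
$C_0t_0^{-\varepsilon_0}+o(1)$ for some $\varepsilon_0>0$.

At the initial time, $e^{it_0\wt H}\wt D(t_0)F(t_0)$ tends for $\rho\to\infty$ to
the corresponding vector for $V$, because $\|\wt V-V\|_0\to0$. That vector differs
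from $\Psi(V,f)$ by at most $C_0t_0^{-\varepsilon_0}$. At the final time,
$F(5R)=f\otimes\phi+o(1)$.

\smallskip\noindent
\emph{Step 2: $5R\le t\le10Z$.} \ Let $r\le R_+$ and put $\sigma\doteq t/Z$. The
points $tv\pm x/2$ have a distance of at least $4R$ from the origin. There $\wt V$
is the sum of $(\nu^2-1/4)r^{-2}$ and $\kappa T^{-1}(\lambda Z/R)^jk(r/Z)$. We
regard $k$ as a radial function on $\RR^3$ and expand in $x$. This gives
$$
\cJ(t)=T^{-1}(\lambda X_1+\lambda^2X_2)+O\big((1+R^2/T)\,t^{-2}\big)\,,
$$
where
\begin{alignat*}{3}
X_1&=\kappa\,\nabla k(\sigma v)\,x/R\,,&\qquad X_2&=0&\qquad&\text{if }j=1\,,\\
X_1&=0\,,&X_2&=\kappa\,x\,k''(\sigma v)\,x/4R^2&&\text{if }j=2\,.
\end{alignat*}
The remainder has the integral $O(1/R+R/T)=o(1)$. The operators $X_1,X_2$ are
smooth in $(\sigma,v)\in[0,10]\times K$, and they are bounded on the ball,
uniformly in $\rho$ and $\lambda$. So we have to find an approximate solution of
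\begin{equation}\label{e5.2}
i\,\tau^{-1}\lambda^2\,\partial_\sigma G=(\fh+\lambda X_1+\lambda^2X_2)\,G\,.
\end{equation}

Put $S\doteq\fh^{-1}(1-P)$, so $\|S\|\le1/e_0$, and $Y\doteq X_2-X_1SX_1$. The
operator $X_1$ maps $\ell=0$ to $\ell=1$, whence $PX_1P=0$, and $Y$ maps $\ell=0$
to $\ell\in\{0,2\}$. Let $\psi(\sigma,v)\in\operatorname{Ran}P$ be the solution of
$$
i\partial_\sigma\psi=\tau M\psi\,,\qquad\psi(0,v)=\psi_{\rm in}\,,\qquad
M\doteq\lambda^{-2}\fh P+PYP\,,
$$
and put
$$
G\doteq\psi-\lambda SX_1\psi-\lambda^2SY\psi\,.
$$
Then both sides of \eqref{e5.2} are equal to $\lambda^2M\psi$, up to terms bounded
by $C\lambda^3$. So the time integral of the resulting error is at most
$C\tau\lambda$.

Next we determine $M$ in the limit where $\rho\to\infty$ and then $\lambda\to0$. As
$\psi_{\rm in}\to\phi$, one has $\|X_i\psi_{\rm in}\|\to0$, $i=1,2$. So only the
matrix element of $Y$ in $\psi_{\rm out}$ survives. The angular mean of $x_ix_k$ is
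$\delta_{ik}r^2/3$. For $j=1$ this matrix element therefore tends to
$-\kappa^2|\nabla k|^2\cot(\vartheta_0-\vartheta_1)/12$, by \eqref{e4.8}. For $j=2$
it tends to $\kappa\,\Delta k/36$. By the choice of $\kappa$ we get, uniformly in
$\sigma$ and $v$,
\begin{equation}\label{e5.3}
M\to(-1)^j\begin{pmatrix}1&-\eta\\-\eta&\eta^2+m_0(\sigma|v|)\end{pmatrix}.
\end{equation}
Here $m_0$ is a fixed smooth function which equals $2$ on $[0,1]$ and vanishes on
$[2,\infty)$.

The eigenvalues of the matrix in \eqref{e5.3} differ by at least $2\eta$. At
$\sigma=0$ the normalized eigenvector for the lower one differs from $(1,0)$ by at
most $C\eta$. At $\sigma=10$ it is proportional to $(\eta,1)$, which represents
$\wt\phi$. By the adiabatic theorem \cite{Ka}, the evolution generated by $\tau$
times this matrix carries the first vector into a multiple of the second, up to an
error $C(\eta)/\tau$. We put
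$$
\wt f(v)\doteq f(v)\,\langle\wt\phi,\psi(10,v)\rangle\,.
$$
Then $f\psi(10,\cdot)$ differs from $\wt f\otimes\wt\phi$ by at most
$C_0\eta+C_0C(\eta)/\tau$, up to terms vanishing in the above limit.

It remains to remove the boundary of the ball. Let $u$ obey the boundary condition,
and let $\theta$ be a real cutoff function vanishing for $r\le R+b$, with
$|\theta'|\le C/b$. The potential exceeds $\rho^{-2}$ on $[R+b,R_+]$ and the
boundary term has the right sign. So integration by parts gives
$$
\|(\theta u)'\|^2+\rho^{-2}\|\theta u\|^2\le
\|\theta'u\|^2+\|\theta u\|\,\|\theta\,\wt hu\|\,.
$$
We iterate this with nested cutoff functions, gaining each time a factor of order
$\rho/b$. We apply it first to the two eigenfunctions and then successively to
$SX_1\psi$ and $SY\psi$. It follows that these functions and their derivatives are
smaller than any power of $1/\rho$ in $L^2(R+3b/2,R_+)$.

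So we may take $F=f(v)\,G$, cut off smoothly in this interval. The $v$-derivatives
of $F$ are bounded uniformly in $\rho$, so the last term in Lemma~\ref{l5.1}
contributes $o(1)$. Since $5R/Z\to0$, the vector $F(5R)$ tends to $f\otimes\phi$
if first $\rho\to\infty$ and then $\lambda\to0$.

\smallskip\noindent
\emph{Step 3: $t\ge10Z$.} \ Put $F=\wt f(v)\,\chi(r/(2R+\sqrt t))\,\wt\phi(r)$. By
the preceding step $\wt\phi(R_+)$ is smaller than any power of $1/\rho$. Beyond
$R_+$ the function $|\wt\phi|$ is convex, decreasing and bounded by
$|\wt\phi(R_+)|(r/R_+)^{1/2-\nu}$. Hence
$\|(i\partial_t-\wt h)F\|\le o(1)\,t^{-(1+\nu)/2}$. On the support of $F$ the points
$tv\pm x/2$ lie in the region where $\wt V=(\nu^2-1/4)r^{-2}$, so
$|\cJ|\le Ct^{-2}$ there. The total error on this interval is $o(1)$, and
$e^{it\wt H}\wt D(t)F(t)$ converges to $\Psi(\wt V,\wt f)$.

\smallskip
Adding the errors in the three steps and at the two junctions, we arrive at
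$$
\limsup_{\lambda\to0}\,\limsup_{\rho\to\infty}\,\|\Psi(\wt V,\wt f)-\Psi(V,f)\|
\le C_0\big(t_0^{-\varepsilon_0}+\eta+C(\eta)/\tau\big)\,.
$$
This is smaller than $\varepsilon$ for suitable $t_0$, $\eta$ and $\tau$.
\end{proof}

We can now iterate the transfer and arrive at our main result.

\begin{theorem}\label{t5.3}
Consider three particles in $\RR^3$.
\begin{itemize}
\item[(a)] For every $\mu<\sqrt3-1$ there are radial pair potentials in $\cS^\mu$
for which the system is not asymptotically complete.
\item[(b)] For every $\mu<(\sqrt{17}-3)/2$ there is a radial pair potential in
$\cS^\mu$ for which the system of three bosons is not asymptotically complete.
\end{itemize}
In both cases there is a non-zero vector, totally symmetric in case (b), which is
orthogonal to all vectors satisfying \eqref{e2.2} and its analogues for the other
pairs. In particular, it is orthogonal to all bound states and scattering states.
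\end{theorem}

\begin{proof}
The classes $\cS^\mu$ decrease with $\mu$. So we may assume $1/2<\mu<\mu_j$, where
$j=1$ in case (a) and $j=2$ in case (b). We start from an admissible potential
$V_2$ and a normalized $f_2\in C_c^\infty(K)$, and we construct $V_k,f_k,t_k$ by
induction on $k\ge2$. Write $H_k$, $\phi_k$ for the corresponding Hamiltonians and
eigenfunctions, and put $\Psi_k\doteq\Psi(V_k,f_k)$.

Given $V_k$ and $f_k$, we choose $t_k\ge k^3$, larger than the preceding times, such
that
$$
\|e^{-it_kH_k}\Psi_k-D_k(t_k)(f_k\otimes\phi_k)\|\le2^{-k}\,,\qquad
\|\one(r\ge t_k/k)\,\phi_k\|\le2^{-k}\,.
$$
Proposition~\ref{p5.2} then provides $V_{k+1}$ and $f_{k+1}$ with
$$
\|V_{k+1}-V_k\|_k\le2^{-k}/t_k\,,\qquad\|\Psi_{k+1}-\Psi_k\|\le2^{-k}\,,\qquad
\|\one(r\le k+1)\,\phi_{k+1}\|\le2^{-k}\,.
$$
The potentials converge to a radial $V\in\cS^\mu$, and the vectors converge to some
$\Psi$ with $\|\Psi\|\ge1/2$. Let $H$ be the Hamiltonian belonging to $V$. Since
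$t_k\|H-H_k\|\to0$, we have
$$
\|e^{-it_kH}\Psi-D_k(t_k)(f_k\otimes\phi_k)\|\to0\,.
$$
So $e^{-it_kH}\Psi$ is asymptotically concentrated in the region
$$
O_k\doteq\{\,k\le|x|\le t_k/k\,,\ \ t_k\le|z|\le2t_k\,\}\,.
$$
If $\Phi$ satisfies \eqref{e2.2}, it follows that
$$
\langle\Phi,\Psi\rangle=\lim_{k\to\infty}
\langle\one_{O_k}e^{-it_kH}\Phi,\,e^{-it_kH}\Psi\rangle=0\,.
$$
This proves (a).

In case (b) the Hamiltonian commutes with the permutations, and $\Psi$ is symmetric
in the particles $1$ and $2$. For large $k$ the three images of $O_k$ under the
cyclic permutations are disjoint. Hence the three images of $\Psi$ are mutually
orthogonal. Their sum is non-zero, totally symmetric, and has the stated property.
\end{proof}

\section{Summary and outlook}

We have determined the rate of decay of the forces which guarantees a complete
particle interpretation of a non-relativistic Bose field. The critical exponent is
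$(\sqrt{17}-3)/2$. For distinguishable particles it is $\sqrt3-1$, the lower end of
the range covered by the theorem of Derezi\'nski.

The potentials of Theorem~\ref{t5.3}(b) belong to the class for which the dynamics
was constructed in \cite{Bu}. So the stability of the algebra of observables does
not by itself entail completeness. In the exceptional state, the probability of
finding two bosons within any fixed distance tends to $0$ along the times $t_k$.
Yet by (A) two of the three asymptotic velocities coincide with certainty. At those
times one thus finds three isolated particles whose joint velocity distribution is
singular. This may be viewed as an instance of the singular spectrum which,
according to \cite[Sec.~5.2]{Bu}, has to be excluded.

We have not decided what happens at the critical exponents themselves. Our
potentials change sign infinitely often, on a very sparse sequence of scales. In
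view of the results for three particles \cite{Wa,Ge,Sk}, it would be of interest to
know whether completeness holds down to $\mu>1/2$, for all particle numbers, if the
potentials behave like pure powers.

\section*{Appendix}

We prove Lemma~\ref{l4.2}. Put $r=R+\rho\xi$, $L\doteq b/\rho$ and
$w_L(\xi)\doteq w(\xi/L)$. The equation becomes $-u''+w_Lu=\wt p\,u$ on $[0,2L]$,
where $u(0)^2+u'(0)^2=1$ and $\sup|\wt p|=O(\rho/R)=o(1/L)$. We must show that
$\mathcal N\doteq\int_0^{2L}u^2=O(L)$.

Integration by parts gives $\int u'^2\le1+2\mathcal N$. The function
$Q\doteq u'^2-w_Lu^2$ satisfies $Q(0)=1$ and $Q'=-w_L'u^2-2\wt p\,uu'$. Hence
$$
Q(\xi)+\int_0^\xi w_L'u^2\le\mathcal M\doteq1+o(1/L)\,(1+\mathcal N)\,.
$$
Where $w_L\le-1/2$ this implies $u^2\le2\mathcal M$. So that region contributes at
most $2L\mathcal M$ to $\mathcal N$.

Where $w_L\ge1/2$ one has $(u^2)''\ge u^2/2$, and $(u^2)'\le0$ at the right end
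point. So $|u|$ is convex and decreasing there, and
$u(\xi)^2\le2e^{-(\xi-\xi')/2}u(\xi')^2$ for $\xi'\le\xi$. In particular,
$$
u^2+u'^2\le Ce^{-cL}\mathcal N\quad\text{at }\xi=3L/2\,.
$$
Inserting this point into the bound for $Q$, we get
$\int w_L'u^2\le\mathcal M+Ce^{-cL}\mathcal N$. Where $|w_L|\le3/4$ one has
$w_L'\ge c/L$. So that region contributes at most $CL(\mathcal M+e^{-cL}\mathcal N)$.
By monotonicity, the region $w_L\ge3/4$ contributes at most a constant times as much
as the region $1/2\le w_L\le3/4$. Altogether
$\mathcal N\le CL+o(1)\,\mathcal N$, which proves the first assertion.

Now let $u_1,u_2$ be two such solutions, possibly for different $\wt p$ and different
boundary values. Their Wronskian at $0$ is, up to a sign, the sine of the difference
of their phases. At $3L/2$ it is exponentially small. Between these points it changes
by at most $\sup|\wt p_1-\wt p_2|\int|u_1u_2|=o(1)$. So the two phases agree up to
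$o(1)$. We may take for $\vartheta_*$ the phase of the solution with $\wt p=0$ and
$u'(2L)=0$. \qed

\end{document}
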